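\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\xw}{\operatorname{xw}}
\newcommand{\subw}{\operatorname{subw}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Pdom}{\Pi_{\mathrm{dom}}}
\newcommand{\Pcard}{\Pi_{\mathrm{card}}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title{Evaluating Existential-Positive Queries Below Their Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The best known combinatorial algorithms for existential-positive queries have
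an exponent given by the least number of variables needed to write the query,
or by its refinement, the submodular width. We show that both bounds can be
beaten. We introduce the \emph{exchange width}, which never exceeds the
submodular width, and prove that every conjunctive query can be decided with
this exponent. In the same time one can find a minimum-weight solution and
prepare to list all solutions in order of weight with logarithmic delay. The
algorithm is deterministic and uses no fast matrix multiplication. It takes
time $\Ot(n^{4t})$ on queries that need $5t$ variables, time $\Ot(N^4)$ on a
binary query of submodular width $5$, and time $\Ot(n^{5/2}+m^{3/2})$ on the
$5$-cycle. A combinatorial improvement of any of these exponents would give a
faster combinatorial algorithm for clique detection. We also compile every
conjunctive query of bounded arity into first-order logic with built-in
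relations, using only a constant number of variables beyond its exchange
width. Built-in relations can therefore save a constant fraction of the
variables.
\end{abstract}

\section{Introduction}

{\bf Overview.}
The standard way to evaluate an existential-positive query is to rewrite it
with as few variables as possible and then to compute its subformulas from the
inside out. With $k$ variables and a database of $n$ elements this takes time
$O(n^k)$~\cite{Vardi}. For bounded arity, and under standard assumptions, no
other method makes further classes of queries fixed-parameter
tractable~\cite{Grohe,Chen}. This fact led Berkholz and Chen~\cite{BC} to
determine what the rewriting costs in formula size.

A quantitative question remains: does the least number of variables also give
the best \emph{exponent}? Fast matrix multiplication sometimes lowers the
exponent, so the question is usually asked for combinatorial algorithms, such
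as those built from joins, projections, sorting and counting. We show that the
answer is no, and we give a general algorithm with a better exponent.

\medskip\noindent
{\bf Measures and their motivations.}
An existential-positive sentence is a disjunction of conjunctive queries, and
these can be evaluated one at a time. The least number of variables needed for
a conjunctive query is the treewidth of its core plus one~\cite{DKV}. Negation
and universal quantification do not lower this number~\cite{BovaChen}. If the
input is measured by its number $N$ of tuples, the corresponding measure is
Marx's submodular width~\cite{Marx}, and the PANDA algorithm runs in time
$\Ot(N^{\subw})$~\cite{PANDA}.

There is good evidence that these exponents are the right ones. For a
self-join-free query of treewidth $\tw$, monotone arithmetic circuits and
$(\min,+)$-circuits, the usual models of dynamic programming, need size
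$n^{\tw+1-o(1)}$~\cite{KPR,FKZ24}. Reductions from standard hard problems
match the submodular width for large families of queries~\cite{LVW,FKZ23,BG}.

The following example shows what these measures miss. The \emph{Wagner graph}
$W$ has vertex set $\mathbb Z_8$, and $i$ is adjacent to $i-1$, $i+1$ and
$i+4$. Its treewidth is $4$. Suppose that every edge carries an $n\times n$
table of weights, and that we want $x_0,\ldots,x_7\in[n]$ of least total
weight. Dynamic programming takes time $\Theta(n^5)$.

In time $O(n^4)$ we can tabulate, for each $i$, the best value $f_i$ of $x_i$
given its three neighbours, with ties broken in favour of the smaller value.
The lexicographically first optimum satisfies all eight equations
$x_i=f_i(x_{i-1},x_{i+1},x_{i+4})$. To list the solutions of these equations,
form the lists
\[
L(x_0,x_4,x_7)=\{x_1 : f_0(x_7,x_1,x_4)=x_0\},\qquad
L'(x_0,x_3,x_4)=\{x_5 : f_4(x_3,x_5,x_0)=x_4\}.
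\]
Each of the two families has total length $n^3$. Run through all
$(x_0,x_3,x_4,x_6)$ and compute $x_7$ by $f_7$. If
$|L(x_0,x_4,x_7)|\le|L'(x_0,x_3,x_4)|$, run through all
$x_1\in L(x_0,x_4,x_7)$ and compute $x_2$ and $x_5$ by $f_2$ and $f_5$. This
produces at most $n\sum|L'|=n^4$ candidates. The solutions with $|L|>|L'|$ are
found in the same way after the symmetry $i\mapsto i+4$. So the optimum is
found in time $O(n^4)$.

Dynamic programming uses the fact that a part of an optimum is determined by
the boundary of that part, but it does so only for parts that do not cross.
The example uses crossing parts at the same time.

\subsection{Our contribution}

We turn this observation into a width measure. Call a polymatroid $h$ on the
variables $V$ of a query \emph{stable} if every set $A$ either is determined
by its boundary $\partial A$ or determines everything:
\[
h(A)=h(\partial A)\qquad\text{or}\qquad h(A)=h(V).
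\]
The \emph{exchange width} $\xw$ is the largest value of $h(V)$ over the stable
polymatroids that respect the given size bounds on the input.

Our main result, Theorem~\ref{thm:main}, is that every conjunctive query can
be evaluated with exponent $\xw$. This covers decision, minimum-weight
solutions, and ranked enumeration of all solutions, under arbitrary degree
constraints. The exchange width is never larger than the submodular width. In
Section~\ref{sec:sep} we show that it can be smaller, as in the following
table. Here $W_t$ is the Wagner graph with each vertex replaced by a
$t$-clique, and logarithmic factors are omitted.

\begin{center}
\begin{tabular}{llll}
query & input & submodular width & exchange width\\ \hline
$W_t$ & $n$ elements & $n^{5t}$ & $n^{4t}$\\
$W_2$ & $N$ tuples & $N^5$ & $N^4$\\
$(2k+1)$-cycle & $n$ elements, $m$ tuples & $mn$ & $n^{2+1/k}+m^{2-1/k}$
\end{tabular}
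\end{center}

\noindent
In the last row, $k\ge2$ and $n^{1+1/k}\le m\le n^{1+1/(k-1)}$. Every entry of
the last column is matched by a reduction from clique detection. We also bound
the possible gain: when the input is measured by its number of elements,
$\xw\ge\frac23(\tw+1)$.

In Section~\ref{sec:logic} we return to variable minimisation. We implement
the method by constant-depth circuits and compile these into first-order
sentences with built-in relations. The query $W_t$ needs $5t$ variables in
first-order logic, but only $4t+5$ with built-in relations.

\subsection{Related work}

Submodular width is due to Marx~\cite{Marx}. Abo Khamis, Ngo and
Suciu~\cite{PANDA} attained it as an exponent and extended it to degree
constraints, and we use their algorithm as a subroutine. Berkholz and
Schweikardt~\cite{BS} treat enumeration, and Deep and Koutris~\cite{DK} treat
ranked enumeration. Abo Khamis and Chen~\cite{Jaguar,Guanaco} recently gave
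new algorithms with essentially the same exponent. The splitting step in
Section~\ref{sec:logic} comes from this line of work.

Algebraic methods can beat these exponents, both for Boolean
queries~\cite{AHS} and, by recent work of Alman and Vassilevska
Williams~\cite{AV}, for weighted cliques. Our algorithm only adds and compares
weights. It escapes the circuit lower bounds of~\cite{KPR,FKZ24} because it
uses the position of a minimum as an address. We know of no earlier
combinatorial algorithm with a worst-case exponent below $\tw+1$ for a
self-join-free query. Our hardness reductions are the clique embeddings
of~\cite{LVW,FKZ23}.

Discarding locally improvable partial solutions is an old idea. It appears as
substitutability in constraint satisfaction~\cite{Freuder} and as locally
shortest paths in the work of Demetrescu and Italiano~\cite{DI}. Listing all
objects by walking back from the local optima is the principle of reverse
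search~\cite{AF}. Systems in which each vertex is a function of its neighbours
are studied as guessing games and storage codes~\cite{Riis,Mazumdar}. The
entropy bounds that we need for $W$ and for the $5$-cycle are dual to the
index coding bounds of Blasiak, Kleinberg and Lubetzky~\cite{BKL} for Cayley
graphs of cyclic groups. What is new here is that such dependencies can be
imposed on an arbitrary input, recursively and within the time bound, so that
these entropy bounds become running times.

Rossman~\cite{Rossman} showed that $k$-clique needs at least $k/4$ variables
even with built-in relations. For coloured subgraph isomorphism, Li, Razborov
and Rossman~\cite{LRR} place the constant-depth exponent between
$\Omega(\tw/\log\tw)$ and $\tw+1$. Rosenthal~\cite{Rosenthal} showed that the
average-case exponent can be $o(\tw)$. Theorem~\ref{thm:logic} goes below
$\tw+1$ in the worst case.

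\section{Preliminaries}

\subsection{Logic and structures}

A \emph{conjunctive query}, or primitive positive sentence, is an
existentially quantified conjunction of atoms. We assume that equalities and
nullary atoms have been removed, and that every variable occurs in an atom.
The \emph{hypergraph} $H=(V,E)$ of the query has the variables as vertices and
the variable sets of the atoms as edges.

A structure with universe $B$ gives an \emph{instance} $I$ of $H$. For each
$e\in E$, the instance has the table $R_e$ of assignments $e\to B$ that
satisfy all atoms with variable set $e$. If all atoms have distinct relation
symbols, every family of tables arises in this way. We let $\|I\|$ be the
total number of tuples, and we allow each $a\in R_e$ to carry a real weight
$\wt_e(a)$.

A \emph{partial solution on} $A\subseteq V$ is a map $a\colon A\to B$ such
that $a|_e\in R_e$ for all edges $e\subseteq A$. Its weight is
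$\sum_{e\subseteq A}\wt_e(a|_e)$. A \emph{solution} is a partial solution on
$V$. Fix linear orders on $V$ and $B$. We order the partial solutions on $A$
by weight, with ties broken lexicographically, and we write $\prec$ for this
order. The \emph{boundary} of $A$ is
\[
\partial A=\{v\in A : v\in e\text{ for some edge }e\not\subseteq A\}.
\]

The hypergraph is always fixed. We use a random access machine that adds and
compares weights in constant time.

\subsection{Polymatroids and width measures}

A \emph{profile} $\Pi$ for $H$ is a finite set of triples $(X,Y,s)$, where
$X\subseteq Y$, the set $Y$ lies in an edge, and $s\ge0$ is rational. We
require that each variable lies in the set $Y$ of some triple with
$X=\emptyset$. An instance \emph{satisfies $\Pi$ at scale $N$} if, for every
triple, there is an edge $e\supseteq Y$ such that each assignment to $X$ has
at most $N^s$ extensions in the projection of $R_e$ to $Y$. Such an instance
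has $N^{O(1)}$ solutions. The notation $\Ot$ hides powers of
$\log(N+\|I\|)$. We use three profiles:
\begin{itemize}
\item $\Pdom=\{(\emptyset,\{v\},1):v\in V\}$, for structures with $N$
elements;
\item $\Pcard=\{(\emptyset,e,1):e\in E\}$, for structures with $N$ tuples;
\item $\Pi_\mu=\Pdom\cup\{(\emptyset,e,\mu):e\in E\}$, for structures with $N$
elements and $N^\mu$ tuples.
\end{itemize}

A \emph{polymatroid} is a monotone submodular function
$h\colon2^V\to\mathbb R$ with $h(\emptyset)=0$. It \emph{satisfies} $\Pi$ if
$h(Y)-h(X)\le s$ for every triple. Submodularity gives the following rule:
\begin{equation}\label{eq:closure}
\text{if }X\subseteq Y\cap U\text{ and }h(X)=h(Y),\text{ then }h(U\cup Y)=h(U).
\end{equation}

A \emph{tree decomposition} assigns a bag $\chi(t)\subseteq V$ to each node
$t$ of a tree, so that every edge lies in a bag and the nodes containing any
given variable form a subtree. The \emph{submodular width} is
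\[
\subw(H,\Pi)=\max_h\ \min_\chi\ \max_t\ h(\chi(t)),
\]
where $h$ ranges over the polymatroids that satisfy $\Pi$ and $\chi$ over the
tree decompositions. The largest polymatroid satisfying $\Pdom$ is $h(U)=|U|$,
so $\subw(H,\Pdom)=\tw(H)+1$.

\begin{definition}
A polymatroid $h$ is \emph{stable} on $H$ if every $A\subseteq V$ satisfies
$h(A)=h(\partial A)$ or $h(A)=h(V)$. The \emph{exchange width} $\xw(H,\Pi)$ is
the maximum of $h(V)$ over the stable polymatroids that satisfy $\Pi$.
\end{definition}

These polymatroids form a finite union of rational polytopes. The maximum is
therefore attained, and it can be computed by linear programming.

\subsection{Disjunctive rules}

We use the following theorem on disjunctive Datalog rules.

\begin{theorem}[Abo Khamis, Ngo and Suciu~\cite{PANDA}]\label{thm:panda}
Fix a hypergraph on $V$, a profile $\Pi$, and a non-empty family $\cT$ of
non-empty subsets of $V$. Let $b$ be the maximum of $\min_{A\in\cT}h(A)$ over
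the polymatroids $h$ that satisfy $\Pi$. Given an instance $I$ that satisfies
$\Pi$ at scale $N$, a deterministic algorithm computes in time
$\Ot(\|I\|+N^b)$ tables $T_A$ of assignments to $A$, for $A\in\cT$, such that
every solution $a$ has $a|_A\in T_A$ for at least one $A\in\cT$.
\end{theorem}

\section{Upper bounds}

\subsection{General upper bound}

\begin{theorem}[General upper bound]\label{thm:main}
For every hypergraph $H$ and profile $\Pi$ there is a deterministic algorithm
with the following behaviour. Given a weighted instance $I$ that satisfies
$\Pi$ at scale $N$, it spends time $\Ot(\|I\|+N^{\xw(H,\Pi)})$ on
preprocessing. It then lists all solutions, without repetition and in order of
weight, with delay $O(\log(N+\|I\|))$.
\end{theorem}

In particular, the preprocessing time suffices to decide the query and to find
a minimum-weight solution. An existential-positive sentence is decided with
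the largest exchange width of its disjuncts as the exponent.

The proof rests on two lemmas. For $a\colon V\to B$ and $b\colon A\to B$, let
$a[b]$ be the map that agrees with $b$ on $A$ and with $a$ elsewhere.

\begin{lemma}[Exchange]\label{lem:exchange}
Let $a$ be a solution, and let $b$ be a partial solution on $A$ that agrees
with $a$ on $\partial A$. Then $a[b]$ is a solution, and $a[b]\prec a$ if and
only if $b\prec a|_A$.
\end{lemma}

\begin{proof}
An edge that is not contained in $A$ meets $A$ only in $\partial A$, so $a$
and $a[b]$ agree on it. The other edges are satisfied by $b$. The weights of
$a[b]$ and $a$ thus differ by the same amount as those of $b$ and $a|_A$. The
first variable on which the two maps differ is also the same for both pairs.
\end{proof}

Let $\cR$ be the family of sets $A$ with $\partial A\ne A$. It contains $V$.
For $\cF\subseteq\cR\setminus\{V\}$ put
\[
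\Pi_\cF=\Pi\cup\{(\partial A,A,0):A\in\cF\}.
\]
This is a profile for the hypergraph $(V,E\cup\cF)$. Its new triples are the
functional dependencies $\partial A\to A$. Boundaries always refer to the
original hypergraph $H$.

\begin{lemma}\label{lem:truncate}
Every polymatroid $h$ that satisfies $\Pi_\cF$ has
$\min_{A\in\cR\setminus\cF}h(A)\le\xw(H,\Pi)$.
\end{lemma}

\begin{proof}
Let $b$ be the minimum and put $h'(U)=\min\{h(U),b\}$. A truncation of a
polymatroid is a polymatroid. Truncation does not increase $h(Y)-h(X)$ for
$X\subseteq Y$, so $h'$ satisfies $\Pi$. Since $V\in\cR\setminus\cF$, we have
$h'(V)=b$. If $A\in\cR\setminus\cF$, then $h'(A)=b=h'(V)$. Every other set has
$h(A)=h(\partial A)$, and hence $h'(A)=h'(\partial A)$. So $h'$ is stable, and
$b\le\xw(H,\Pi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $w=\xw(H,\Pi)$.

\emph{Preprocessing.}
We use a recursive procedure. A call receives a family
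$\cF\subseteq\cR\setminus\{V\}$ and, for each $A\in\cF$, a table $F_A$ of
partial solutions on $A$, no two of which agree on $\partial A$. The first
call has $\cF=\emptyset$. A call does the following.
\begin{enumerate}
\item Add the tables $F_A$ to $I$, where $F_A$ replaces $R_A$ if $A$ is
already an edge. The resulting instance satisfies $\Pi_\cF$. Apply
Theorem~\ref{thm:panda} to it with $\cT=\cR\setminus\cF$.
\item For each $A\in\cT$, delete from $T_A$ the tuples that are not partial
solutions of $I$. Group the remaining tuples by their values on $\partial A$,
and sort each group by $\prec$. Store the table with an index for searching.
\item For each $A\in\cT\setminus\{V\}$, let $F_A$ consist of the first tuple
of each group of $T_A$. Make a recursive call with $\cF\cup\{A\}$, passing on
$F_A$ and the tables that were received.
\end{enumerate}
The family $\cF$ grows with each level, so the number of calls depends only on
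$H$. By Lemma~\ref{lem:truncate}, every use of Theorem~\ref{thm:panda} has
$b\le w$. By induction on the level, each call takes time $\Ot(\|I\|+N^w)$,
and this also bounds the size of its tables.

\emph{What the tables contain.}
A \emph{root} is a tuple in a stored table on $V$. Every root is a solution.
Suppose that $a$ is a solution, that $a|_A$ lies in a stored table on $A$, and
that $b$ is the next tuple in its group. Then we call $a[b]$ a
\emph{successor} of $a$. By Lemma~\ref{lem:exchange}, it is a solution and it
is larger than $a$. A solution has at most one successor for each stored
table, and all of them can be found in logarithmic time.

We claim that every solution $a$ is a root or a successor. Follow the
recursion from the first call, maintaining that $a|_A\in F_A$ for all
$A\in\cF$. Then $a$ is a solution of the instance in step~1, so $a|_A\in T_A$
for some $A\in\cT$, and this tuple survives step~2. If $A=V$, then $a$ is a
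root. If $a|_A$ has an immediate predecessor $b$ in its group, then $a$ is a
successor of the solution $a[b]$. Otherwise $a|_A\in F_A$, and we pass to the
call for $\cF\cup\{A\}$. The recursion is finite, so the claim follows.

\emph{Enumeration.}
At the end of the preprocessing, put the roots into a balanced search tree
ordered by $\prec$, without duplicates. Then repeatedly remove and output the
least element, and insert those of its successors that are not yet present.
The search tree only ever holds solutions that are larger than all earlier
outputs. The least solution that has not been output is a root or a successor
of an earlier output, so it is in the search tree. Hence the solutions appear
in the order $\prec$, each exactly once. The search tree has $N^{O(1)}$
elements, which gives the bound on the delay.
\end{proof}

We next show that the new exponent is never worse than the old one.

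\begin{prop}\label{prop:subw}
If $h$ is stable on $H$, then every tree decomposition of $H$ has a bag with
$h(\chi(t))=h(V)$. Consequently $\xw(H,\Pi)\le\subw(H,\Pi)$.
\end{prop}

\begin{proof}
Suppose that every bag has value less than $h(V)$. Root the tree, and let
$V_t$ be the union of the bags at or below $t$. We show by induction that
$h(V_t)=h(\chi(t))$. For a child $s$ of $t$ we have $h(V_s)=h(\chi(s))<h(V)$,
so $h(V_s)=h(\partial V_s)$ by stability. An edge that is not contained in
$V_s$ lies in a bag outside the subtree of $s$, so
$\partial V_s\subseteq\chi(t)$. By~\eqref{eq:closure}, adding the sets $V_s$
to $\chi(t)$ does not change its value. At the root we obtain a bag of value
$h(V)$, a contradiction.
\end{proof}

\subsection{The case of the Wagner graph}

Let $W_t$ have vertex set $\mathbb Z_8\times[t]$. Two distinct vertices
$(i,j)$ and $(i',j')$ are adjacent if $i=i'$ or if $i$ and $i'$ are adjacent
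in $W$. We call $\{i\}\times[t]$ \emph{block} $i$.

\begin{lemma}\label{lem:wagner-upper}
If $h$ is stable on $W_t$ and every block has value at most $c$, then
$h(V)\le4c$.
\end{lemma}

\begin{proof}
Write $h(047)$ for the value of the union of blocks $0$, $4$ and $7$, and
similarly for other unions. Suppose that $h(V)>4c$. Let $A$ be the union of a
block and its three neighbours. Then $h(A)\le4c<h(V)$, so
$h(A)=h(\partial A)$, and $\partial A$ lies in the three neighbours.
By~\eqref{eq:closure}, adding a block to a set that contains its three
neighbours does not change the value. Applying this to blocks $2$ and $5$, to
block $0$, and to block $7$ gives
\[
h(V)=h(013467),\qquad h(0147)=h(147),\qquad h(03467)=h(0346).
\]
By submodularity,
\[
h(V)+h(047)\le h(0147)+h(03467)=h(147)+h(0346)\le4c+h(034).
\]
The same argument with all indices shifted by $4$ gives
$h(V)+h(034)\le4c+h(047)$. The sum of the two inequalities is $2h(V)\le8c$, a
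contradiction.
\end{proof}

\subsection{The case of odd cycles}

\begin{lemma}\label{lem:cycle-upper}
For $k\ge2$, the cycle $C_{2k+1}$ satisfies
$\xw(C_{2k+1},\Pi_\mu)\le\max\{2+\frac1k,\ (2-\frac1k)\mu\}$.
\end{lemma}

\begin{proof}
Let $h$ be stable and satisfy $\Pi_\mu$, and suppose that
$h(V)>(2-\frac1k)\mu$. For each vertex $v$ there is a tree decomposition whose
bags have the form $\{v\}\cup e$ with $e$ an edge. By
Proposition~\ref{prop:subw},
\[
h(\{v\})\ge h(V)-\mu>(1-\tfrac1k)\mu .
\]
By submodularity, extending a path by an edge $e$ at its endpoint $v$ raises
its value by at most $h(e)-h(\{v\})<\mu/k$. A path with $k$ edges therefore
has value at most $\mu+(k-1)\mu/k<h(V)$. By stability, it has the same value
as the set of its two endpoints.

Let $c_j$ be the average value of the $2k+1$ paths with $j$ edges. We have
just shown that $c_k\le2c_0$. A path with $k+1$ edges contains both endpoints
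of the complementary path, which has $k$ edges. So $c_{k+1}=h(V)$
by~\eqref{eq:closure}. Submodularity gives $c_{j+1}+c_{j-1}\le2c_j$ for
$1\le j\le k$. Therefore
\[
h(V)=c_{k+1}\le c_k+\frac{c_k-c_0}{k}\le\Bigl(2+\frac1k\Bigr)c_0\le2+\frac1k .
\qedhere
\]
\end{proof}

\section{Separation theorems}\label{sec:sep}

We now determine both widths for the two families. The proofs use
Lemmas~\ref{lem:wagner-lower} and~\ref{lem:cycle-lower} from the next section.

Call an exponent $w$ \emph{clique-hard} for $(H,\Pi)$ if there is a $K\ge3$
such that the following holds for every $\eps>0$. An algorithm that decides
the existence of a solution in time $O(\|I\|+N^{w-\eps})$ yields, by a
combinatorial reduction, an algorithm that detects $K$-cliques in $p$-vertex
graphs in time $O(p^{K-\eps'})$ for some $\eps'>0$. No combinatorial algorithm
with such a running time is known.

\begin{theorem}\label{thm:wagner}
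Let $t\ge1$.
\begin{itemize}
\item $\xw(W_t,\Pdom)=4t$, whereas $\subw(W_t,\Pdom)=\tw(W_t)+1=5t$.
\item If $t$ is even, then $\xw(W_t,\Pcard)=2t$, whereas
$\subw(W_t,\Pcard)=5t/2$.
\end{itemize}
In both cases the exchange width is clique-hard.
\end{theorem}

\begin{proof}
Under $\Pdom$, every block has value at most $c=t$. If $t$ is even, a block is
covered by $t/2$ edges, so under $\Pcard$ it has value at most $c=t/2$.
Lemma~\ref{lem:wagner-upper} gives $\xw\le4c$. Since $\tw(W)=4$~\cite{APC},
the graph $W_t$ has a tree decomposition whose bags are unions of at most five
blocks. This gives $\subw\le5c$. The lower bounds and the hardness are
Lemma~\ref{lem:wagner-lower}.
\end{proof}

\begin{theorem}\label{thm:cycle}
Let $k\ge2$, and let $\mu$ be rational with
$1+\frac1k\le\mu\le1+\frac1{k-1}$. Then
\[
\xw(C_{2k+1},\Pi_\mu)=\max\Bigl\{2+\frac1k,\ \Bigl(2-\frac1k\Bigr)\mu\Bigr\},
\qquad \subw(C_{2k+1},\Pi_\mu)=1+\mu .
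\]
The exchange width is clique-hard. It is smaller than the submodular width
whenever $\mu$ lies strictly inside the interval.
\end{theorem}

\begin{proof}
The upper bound on $\xw$ is Lemma~\ref{lem:cycle-upper}. A tree decomposition
with bags $\{v\}\cup e$ gives $\subw\le1+\mu$. The lower bounds and the
hardness are Lemma~\ref{lem:cycle-lower}. The inequalities $2+\frac1k<1+\mu$
and $(2-\frac1k)\mu<1+\mu$ are equivalent to $\mu>1+\frac1k$ and
$\mu<1+\frac1{k-1}$, respectively.
\end{proof}

For a structure with $n$ elements and $m$ tuples, take
$\mu=\frac{2k+1}{2k-1}$ and $N=\max\{n,m^{1/\mu}\}$. Theorem~\ref{thm:main}
then handles the $(2k+1)$-cycle with preprocessing time
$\Ot(n^{2+1/k}+m^{2-1/k})$. For the $5$-cycle and $m=n^{5/3}$, the exponent of
$n$ drops from $8/3$ to $5/2$.

\section{Lower bounds}

\subsection{Families of touching sets}

Two sets of variables \emph{touch} if some edge meets both. A \emph{touching
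family} is a list $S_1,\ldots,S_K$ of non-empty connected sets that pairwise
touch. In a tree decomposition, the nodes whose bags meet $S_i$ form a
subtree, and these subtrees pairwise intersect. Hence some bag meets every
$S_i$.

\begin{lemma}\label{lem:touch}
Let $S_1,\ldots,S_K$ be a touching family and let $\lambda>0$. Put
$J(U)=\{i:S_i\cap U\ne\emptyset\}$ and $h(U)=\lambda|J(U)|$, and suppose that
$h$ satisfies $\Pi$. Then $\xw(H,\Pi)\ge\lambda K$. If moreover $K\ge3$ and no
edge meets every $S_i$, then $\lambda K$ is clique-hard for $(H,\Pi)$.
\end{lemma}

\begin{proof}
The function $h$ is a coverage function and hence a polymatroid. Suppose that
$h(A)<h(V)$, so that some $S_j$ avoids $A$, and let $S_i$ meet $A$. If
$S_i\not\subseteq A$, then $S_i$ meets $\partial A$ because it is connected.
If $S_i\subseteq A$, then it meets $\partial A$ because it touches $S_j$. So
$h(A)=h(\partial A)$, and $h$ is stable.

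The reduction is that of~\cite{LVW,FKZ23}. Let $G$ be a graph with $p$
vertices. The values of a variable $v$ are the maps from $J(\{v\})$ to the
vertices of $G$. For each map on $J(e)$ that sends distinct indices to
adjacent vertices, the table $R_e$ contains the assignment formed by its
restrictions. Since $S_i$ is connected, a solution gives the index $i$ the
same vertex everywhere. Since the sets pairwise touch, these $K$ vertices form
a clique. Conversely, every $K$-clique gives a solution. The instance is built
in time $O(p^{K-1})$. It satisfies $\Pi$ at scale $N=p^{1/\lambda}$, and
$N^{\lambda K}=p^K$.
\end{proof}

A graph of treewidth $\tw\le3$ has a complete minor on $\tw+1$ vertices, so
its exchange width under $\Pdom$ is $\tw+1$. The Wagner graph thus has the
least treewidth at which a gain is possible.

\begin{lemma}\label{lem:wagner-lower}
Let $(\Pi,\lambda)$ be $(\Pdom,1)$ or $(\Pcard,\frac12)$. Then
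$\subw(W_t,\Pi)\ge5t\lambda$ and $\xw(W_t,\Pi)\ge4t\lambda$, and the exponent
$4t\lambda$ is clique-hard.
\end{lemma}

\begin{proof}
Take a tree decomposition of $W_t$. For each block, the nodes whose bags
contain the whole block form a subtree. The subtrees of adjacent blocks
intersect, because the union of the two blocks is a clique. They therefore
define a tree decomposition of $W$. As $\tw(W)=4$, some bag contains five
whole blocks. The polymatroid $h(U)=\lambda|U|$ satisfies $\Pi$ and gives this
bag a value of at least $5t\lambda$.

The $4t$ sets $\{(2i,j),(2i+1,j)\}$ with $0\le i\le3$ and $j\in[t]$ form a
touching family. They are disjoint, so a vertex meets one of them and an edge
meets at most two. Now apply Lemma~\ref{lem:touch}.
\end{proof}

\begin{lemma}\label{lem:cycle-lower}
Let $k$ and $\mu$ be as in Theorem~\ref{thm:cycle}. Then
$\subw(C_{2k+1},\Pi_\mu)\ge1+\mu$. Both $2+\frac1k$ and $(2-\frac1k)\mu$ are
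clique-hard lower bounds on $\xw(C_{2k+1},\Pi_\mu)$.
\end{lemma}

\begin{proof}
The $2k+1$ arcs of $k$ consecutive vertices form a touching family. A vertex
meets $k$ of them and an edge meets $k+1$. Lemma~\ref{lem:touch} with
$\lambda=1/k$ gives the exponent $2+\frac1k$.

Next, contract two edges to obtain $C_{2k-1}$, and take the preimages of its
$2k-1$ arcs of $k-1$ vertices. A vertex meets $k-1$ of these sets and an edge
meets at most $k$. Since $(k-1)\mu/k\le1$, Lemma~\ref{lem:touch} applies with
$\lambda=\mu/k$. It gives the exponent $(2-\frac1k)\mu$.

For the submodular width, let $J$ belong to the first family, and put
\[
h(U)=\alpha|J(U)|+\beta|U|,\qquad
\alpha=\frac{2-\mu}{k-1}\ge0,\qquad \beta=\frac{k\mu-k-1}{k-1}\ge0 .
\]
A vertex has value $k\alpha+\beta=1$, and an edge has value
$(k+1)\alpha+2\beta=\mu$. Every tree decomposition has a bag that meets all
$2k+1$ arcs. This bag has at least three vertices, because two vertices meet
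at most $2k$ arcs. Its value is at least $(2k+1)\alpha+3\beta=1+\mu$.
\end{proof}

\subsection{A limit on the gain}

\begin{theorem}\label{thm:limit}
Every hypergraph satisfies $\xw(H,\Pdom)\ge\frac23(\tw(H)+1)$.
\end{theorem}

\begin{proof}
Let $G$ be the graph on $V$ in which two variables are adjacent if they share
an edge of $H$. It has the same boundaries and the same treewidth as $H$. A
\emph{separation} is a pair $(C,D)$ with $C\cup D=V$ and no edge between
$C\setminus D$ and $D\setminus C$. Its order is $|C\cap D|$. A \emph{tangle}
of order $\theta$ declares one side of each separation of order less than
$\theta$ to be \emph{small}, in such a way that $G$ is not the union of the
subgraphs induced by three small sides.

We use two results of Robertson and Seymour~\cite[(5.2) and (12.1)]{RS}.
First, $G$ has a tangle of order $\theta\ge\frac23(\tw(G)+1)$. Second, let
$h(U)$ be the least order of a separation whose small side contains $U$, and
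let $h(U)=\theta$ if there is none. Then $h$ is the rank function of a
matroid. It satisfies $\Pdom$, and $h(V)=\theta$.

It remains to show that $h$ is stable. Let $h(A)<\theta$, so that $A$ lies in
a small side $A'$. Choose a separation $(C,D)$ of order $h(\partial A)$ whose
small side $C$ contains $\partial A$, and put $U=A\setminus\partial A$. All
neighbours of $U$ lie in $A\subseteq C\cup U$. So $(C\cup U,\ D\setminus U)$
is a separation, and its order is at most $h(\partial A)$. The sets $A'$, $C$
and $D\setminus U$ together cover all vertices and edges of $G$, so
$D\setminus U$ is not small. Thus $C\cup U$ is small, and
$h(A)\le h(\partial A)$.
\end{proof}

\section{Compilability with built-in relations}\label{sec:logic}

A sentence with \emph{built-in relations} may use finitely many additional
relation symbols, whose interpretation on the universe $[n]$ depends only on
$n$. It \emph{defines} a query if the two agree on all structures with
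universe $[n]$, for all $n$. In this section, circuits have AND and OR gates
of unbounded fan-in and NOT gates, and all weights are zero.

\begin{theorem}\label{thm:logic}
Let $\varphi$ be a conjunctive query with hypergraph $H$. Let $r$ be the
largest size of an edge, and let $w=\xw(H,\Pdom)$.
\begin{itemize}
\item For every $\eps>0$, the query $\varphi$ is decided by randomised
constant-depth circuits with $O(n^{w+\eps})$ wires and one-sided error, and by
deterministic constant-depth circuits with $O(n^{w+r+\eps})$ wires.
\item The query $\varphi$ is defined by a first-order sentence with built-in
relations that uses $\lfloor w\rfloor+r+3$ variables.
\end{itemize}
\end{theorem}

Taking disjunctions extends the theorem to existential-positive sentences.

\begin{corollary}
For every $t\ge1$ there is a conjunctive query over binary relations that
needs $5t$ variables in first-order logic, but can be defined with $4t+5$
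variables using built-in relations.
\end{corollary}

\begin{proof}
Take the query with graph $W_t$ and a separate symbol for each edge. It is its
own core, so it needs $\tw(W_t)+1=5t$ variables~\cite{DKV,BovaChen}. Now apply
Theorems~\ref{thm:wagner} and~\ref{thm:logic}.
\end{proof}

Small constant-depth circuits cannot sort or count, so we cannot use
Theorem~\ref{thm:panda}. We replace it by sampling and table lookups. The
proof needs three lemmas. The first performs many lookups at once by routing
with combining, as in Ranade's emulation of shared memory~\cite{Ranade}.

\begin{lemma}[Lookup]\label{lem:lookup}
Let $\eps>0$ and $M\le n^{O(1)}$. There is a random constant-depth circuit
with $O(Mn^\eps)$ wires and the following behaviour. Its input consists of $M$
slots, each empty or holding a record that consists of a key and a value of
$O(\log n)$ bits. Each slot receives either nothing or a value that occurs
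with its key. For each input and each non-empty slot, with probability
$1-o(1)$ that slot receives the least value that occurs with its key.
\end{lemma}

\begin{proof}
Let $p$ be a power of two with $p=\Theta(n^{\eps/5})$, and let $\ell\ge1$ be
least with $p^{\ell-1}\ge M$. Then $\ell=O(1)$ and $p^\ell\le p^2M$. Give the
slots distinct random addresses in $[p]^\ell$. Independently, hash the keys to
$[p]^\ell$ by a random $\mathbb F_2$-affine map, so that the hashes of
distinct keys are uniform and pairwise independent.

The circuit has layers $0,\ldots,\ell$, each with node set $[p]^\ell$. The
\emph{route} of a record with address $x$ and hash $y$ visits the node
$(y_1,\ldots,y_j,x_{j+1},\ldots,x_\ell)$ in layer $j$. Each node keeps the
least record that reaches it, comparing first keys and then values, and sends
this record on along its route. Replies then travel backwards. The reply of a
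node in the last layer is the record it has kept. Any other node that holds a
record copies the reply of the node to which it sent that record. A slot
outputs the value in its reply if the key is its own.

Each bit of a hash is a parity of $O(\log n)$ bits. Using truth tables on
blocks of $\log p$ bits, it is computed in constant depth with
$p\log^{O(1)}n$ wires. A node has $p$ predecessors, so hashing and comparing
their records takes $p^2\log^{O(1)}n$ wires. The total is $O(Mn^\eps)$.

Fix a non-empty slot, and a slot that holds the least value with the same key.
Two routes with different keys meet in a given layer with probability at most
$p^{-\ell}$. So with probability at least $1-2(\ell+1)/p$, no route with
another key meets either of our two routes. In that case all nodes on both
routes hold our key, and their common last node holds the least value. This
record is returned along the first route.
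\end{proof}

To search a table, we add the requests as further slots with a value $\infty$
that exceeds all proper values. The next lemma will show that the circuit can
always make progress.

\begin{lemma}[Progress]\label{lem:progress}
Let $w'>w$, let $m$ be a sufficiently large integer, and put
$L=\lceil w'm\rceil$. Let $g\colon2^V\to\{0,\ldots,L\}$ satisfy
$g(\emptyset)=0$, $g(V)=L$, and $g(\{v\})\le m$ for all $v$. Then one of the
following holds.
\begin{itemize}
\item[(P)] $g(A)>g(B)$ for some $A\subseteq B$.
\item[(X)] $g(\partial A)<g(A)<L$ for some $A$.
\item[(J)] $g$ is monotone, and $g(A)+g(B)+2\le g(A\cup B)+g(A\cap B)$ for
some $A,B$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that there are counterexamples $g_m$ for infinitely many $m$. A
subsequence of the functions $g_m/m$ converges to some $h$. Since (P) and (J)
fail, $h$ is a polymatroid. Since (P) and (X) fail, each $A$ has
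$g_m(A)=g_m(\partial A)$ or $g_m(A)=g_m(V)$, so $h$ is stable. It satisfies
$\Pdom$ and has $h(V)=w'>w$, a contradiction.
\end{proof}

\begin{lemma}[From circuits to formulas]\label{lem:formulas}
Let $k>r$ be an integer. Suppose that $\varphi$ is decided, from the
characteristic vectors of the tables $R_e$, by constant-depth circuits with
$o(n^k)$ wires. Then $\varphi$ is defined by a first-order sentence with
built-in relations that uses $k+2$ variables.
\end{lemma}

\begin{proof}
We may assume that all gates are OR or NOR gates with fan-in and fan-out at
most $n$, that wires join consecutive layers, and that the number of layers
does not depend on $n$. This is achieved by inserting trees of depth at most
$k$ and unary OR gates, at the cost of a constant factor in size. For large
$n$, we can name the gates of each layer by tuples in $[n]^k$.

We construct formulas $\gamma_j(\bar x)$ which say that gate $\bar x$ of layer
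$j$ outputs $1$. An input gate is named by its tuple followed by a label for
its edge $e$. So $\gamma_0$ is a Boolean combination of atoms and built-in
relations.

If the $y$-th wire into gate $\bar x$ of layer $j+1$ is the $y'$-th wire out
of gate $\bar x'$, put $\pi(\bar x,y)=(\bar x',y')$. Extend this injection to
a permutation $\pi$ of $[n]^{k+1}$. Let the built-in relation $U$ mark the
pairs $(\bar x,y)$ that denote wires. Then $\gamma_{j+1}(\bar x)$ is
\[
\exists y\,\bigl(U(\bar x,y)\wedge\gamma_j(\pi(\bar x,y))\bigr)
\]
or its negation, according to a built-in relation that gives the type of the
gate. Here $\gamma_j$ ignores the last coordinate of its argument.

To express the substitution we use the construction of Bene\v{s}~\cite{Benes}.
A permutation of a set $[n]\times S$ defines an $n$-regular bipartite
multigraph on two copies of $S$, with one edge from $s$ to $s'$ for each pair
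$(i,s)\mapsto(i',s')$. This multigraph has a proper edge colouring with $n$
colours. If $c$ is the colour of that edge, the permutation factors into the
three permutations
\[
(i,s)\mapsto(c,s)\mapsto(c,s')\mapsto(i',s').
\]
Recursing on the middle one, separately for each $c$, writes $\pi$ as a
product of $2k+1$ permutations. Each of them changes only one coordinate, and
the sequence of these coordinates does not depend on $n$. If $\rho$ changes
only coordinate $i$, then $\psi(\rho(\bar z))$ is equivalent to
\[
\exists u\,\bigl(G_\rho(\bar z,u)\wedge\exists z_i\,(z_i=u\wedge\psi(\bar z))\bigr),
\]
where the built-in relation $G_\rho$ gives the new value of that coordinate.
So $k+2$ variables suffice for all the $\gamma_j$, and a further built-in
relation marks the output gate.

For each of the finitely many remaining $n$, name the elements by built-in
unary relations. Then $\varphi$ is a Boolean combination of statements about
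single tuples, and each of these uses at most $r$ variables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:logic}]
The singletons in a largest edge form a touching family, so $w\ge r\ge1$ by
Lemma~\ref{lem:touch}. Put $w'=w+\eps/3$. Choose $m\ge3/\eps$ and $L$ as in
Lemma~\ref{lem:progress}, and let $q=\lceil n^{1/m}\rceil$. Then $m<L$ and
$q^L=O(n^{w+2\eps/3})$.

\emph{States.}
The circuit is organised as a tree of states that does not depend on $n$. A
\emph{state} is a function $g\colon2^V\to\{0,\ldots,L\}$. For each $A$ with
$g(A)<L$, the circuit holds an array $T_A$ of $q^{g(A)}$ slots, each empty or
holding a map $A\to[n]$. The first state has $g(\emptyset)=0$ and
$g(\{v\})=m$ for all $v$, with arrays that list all assignments. It has
$g(A)=L$ for all other sets.

To \emph{filter} $T_A$ is to look up the restriction of each entry in $R_e$,
for all edges $e\subseteq A$, and to empty every slot for which some lookup
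does not succeed. Only partial solutions survive, and any given one survives
with probability $1-o(1)$. A state with $g(V)<L$ is a leaf. There the circuit
filters $T_V$ and accepts if an entry survives. So the circuit never accepts
an instance without a solution.

Suppose now that a solution exists, and let $a$ be the least one. Say that the
arrays are \emph{good} if $a|_A$ occurs in $T_A$ whenever $g(A)<L$. They are
good at the start. For each state with $g(V)=L$, fix one case of
Lemma~\ref{lem:progress} together with its witnessing sets. We define one or
two children of the state, using fresh randomness. Each child lowers one value
of $g$ and replaces the corresponding array. We show that, for large $n$, good
arrays lead to good arrays at some child with probability at least $1/3$.

\emph{Case (P).}
Lower $g(A)$ to $g(B)$, and let $T_A$ be the slotwise restriction of $T_B$.
The arrays stay good.

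\emph{Case (X).}
Filter $T_A$. Then let each slot of $T_{\partial A}$ look up its least
extension in $T_A$. The replies form the new $T_A$, and $g(A)$ is lowered to
$g(\partial A)$. By Lemma~\ref{lem:exchange} and the choice of $a$, the least
partial solution on $A$ that extends $a|_{\partial A}$ is $a|_A$. So the
arrays stay good with probability $1-o(1)$.

\emph{Case (J).}
By monotonicity, $g(A)$ and $g(B)$ are at most $g(A\cup B)-2$, so both arrays
exist. Put $d=g(B)-g(A\cap B)+1$ and $\theta=q^d$. Let $D$ be the number of
slots of $T_B$ that agree with $a$ on $A\cap B$.

For the first child, colour the slots of $T_B$ independently at random with
$\theta$ colours. For each slot of $T_A$ and each colour, look up an entry of
$T_B$ that has this colour and agrees with the slot on $A\cap B$, and combine
the two entries. The results form the new $T_{A\cup B}$, and $g(A\cup B)$ is
lowered to $g(A)+d\le g(A\cup B)-1$. Suppose that $D<\theta$. Then a given
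slot that holds $a|_B$ is the only one of its colour among these $D$ slots
with probability at least $(1-1/\theta)^{\theta-1}\ge\exp(-1)$. In that event,
$a|_{A\cup B}$ enters the new array with probability $1-o(1)$.

A second child is present if $g(A\cap B)\ge1$. It lowers $g(A\cap B)$ by one.
The new $T_{A\cap B}$ consists of the restrictions of
$q^{g(A\cap B)-1}=q^{g(B)}/\theta$ independent random slots of $T_B$. Suppose
that $D\ge\theta$. Then $\theta\le q^{g(B)}$, so this child is present, and
its array contains $a|_{A\cap B}$ with probability at least $1-\exp(-1)$.

\emph{Size and error.}
The tree of states has depth at most $2^{|V|}L$. The circuit therefore
consists of a constant number of lookups, each on $O(q^L+n^r)$ slots. By
Lemma~\ref{lem:lookup}, applied with $\eps/3$, it has constant depth and
$O(n^{w+\eps})$ wires. It accepts every satisfiable instance with probability
bounded below by a positive constant, which repetition raises to $2/3$.

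The circuit reads $O(n^r)$ input bits. By a union bound over all inputs, the
disjunction of $O(n^r)$ independent copies is correct everywhere for some
choice of the random bits. This proves the first item. For the second, let
$k=\lfloor w\rfloor+r+1$, choose $\eps$ with $w+r+\eps<k$, and apply
Lemma~\ref{lem:formulas}.
\end{proof}

We close with the limits of these results. The exchange width is clique-hard
for the families of Section~\ref{sec:sep}, but we have not shown that it is
the optimal combinatorial exponent for every query. By
Theorems~\ref{thm:wagner} and~\ref{thm:limit}, the infimum of
$\xw(H,\Pdom)/(\tw(H)+1)$ lies between $2/3$ and $4/5$, and we do not know its
value. Finally, the algorithm decides, optimises and enumerates, but it does
not count solutions.

\end{document}
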